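\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv} \DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Frob}{Frob} \DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\supp}{supp} \DeclareMathOperator{\N}{N}
\newcommand{\OO}{\mathcal{O}} \newcommand{\br}{\mathscr{B}}
\newcommand{\A}{\mathscr{A}} \newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathcal{G}} \newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}} \newcommand{\g}{\mathfrak{g}}
\newcommand{\x}{\mathfrak{x}} \newcommand{\p}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}} \newcommand{\n}{\mathfrak{n}}
\newcommand{\cc}{\mathsf{c}} \newcommand{\eps}{\varepsilon}
\newcommand\PP{\mathbb{P}} \newcommand\ZZ{\mathbb{Z}}
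\newcommand\QQ{\mathbb{Q}} \newcommand\RR{\mathbb{R}}
\newcommand\Gm{\mathbb{G}_\mathrm{m}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[Soluble varieties in a family over a torus]
{The number of soluble varieties in a family over an arbitrary algebraic torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05 (primary), 11D45, 14F22, 14M25 (secondary)}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the number of rational points of bounded height on an algebraic torus at which finitely many given Brauer group elements vanish. The number field, the torus, the Brauer group elements and the big line bundle defining the height are all arbitrary. The formula involves a power of $\log\log B$ in general, and determines exactly when Loughran's conjecture holds in this setting. We also count everywhere locally soluble varieties in families of twists.
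\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective variety over a number field $F$ with a height function $H$. Given an open subset $U\subset X$ and a finite subgroup $\br\subset\Br U$, write $U(F)_\br$ for the set of rational points at which every element of $\br$ vanishes. These are the points above which the associated product of Brauer--Severi schemes has a rational point, and one would like to understand
$$N(U,H,\br,B)=\#\{x\in U(F)_\br: H(x)\le B\}.$$
Serre \cite{Ser} gave upper bounds on projective space and asked whether they are sharp. For anticanonical heights and suitable $X$ and $U$, Loughran \cite[Conj.~1.5]{Lou} conjectured that
\begin{equation}\label{eq:conj}
N(U,H,\br,B)\sim cB(\log B)^{\rho(X)-\Delta_X(\br)-1},\quad
\Delta_X(\br)=\sum_{D\in X^{(1)}}\Big(1-\frac1{|\partial_D(\br)|}\Big),
\end{equation}
where $\rho(X)$ is the Picard rank and $\partial_D$ the residue map. He proved this when $U$ is the open orbit of a toric variety \cite[Thm.~1.1]{Lou}, under three hypotheses: the torus is anisotropic, $\br$ is algebraic, and $H$ is the Batyrev--Tschinkel height.

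An analogue for semisimple groups was obtained in \cite{LTT}, the conjectures were extended and refined in \cite{LS,LRS}, and Sofos \cite{Sof} has treated Serre's problem in many variables. For split tori over $\QQ$, character sums have given asymptotic formulae for diagonal conics \cite{LRS}, for Fermat curves \cite{KPSS}, and for systems of monomial quaternion algebras on projective space (Chan, Koymans and Rome \cite{CKR}). New behaviour appears in higher Picard rank. Browning, Lyczak and Sarapin \cite{BLS} found a family of quadrics over $\PP^1\times\PP^1$ in which a thin set dominates, and Wilson \cite{Wil} showed that a factor $\log\log B$ appears once it is removed. Recently Mitankin, Sch\"afer, Schindler and Wilsch \cite{MSSW} considered split toric varieties over $\QQ$. They handle fibre products of families which each involve Cox coordinates of a single degree, provided that a certain integral converges.

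\subsection{Statement of results}
Our main result removes all three hypotheses from Loughran's theorem. Let $X$ be a smooth projective toric variety for a torus $T$ over $F$, with open orbit $U\cong T$. Let $H$ be the height attached to an adelically metrised big line bundle $L$. Let $a(L)$ be the least $a\in\RR$ for which $aL+K_X$ lies in the effective cone $\mathrm{Eff}(X)$, and consider the non-zero polyhedral cone
$$C_L=\{y\in \mathrm{Eff}(X)^\vee:\langle y,a(L)L+K_X\rangle=0\}.$$
The \emph{support} of a face $C'$ of $C_L$ is the set of boundary components $D$ of $X$ for which $\langle\cdot,D\rangle$ does not vanish identically on $C'$.

By a \emph{cover} we mean a finite \'etale morphism $U'\to U$ with $U'$ geometrically connected and $U'(F)_\br\ne\emptyset$. The normalisation of $X$ in $U'$ is toric, so it has a unique prime divisor $D'$ above each boundary component $D$. Call a non-zero face $C'$ \emph{unramified} if $D'/D$ is unramified for all $D\in\supp C'$, and then put
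$$b(U',C')=\dim C'-\sum_{D\in\supp C'}\Big(1-\frac{1}{|\partial_{D'}(\br)|}\Big).$$
Let $b(U')$ be the largest of these numbers, and let $m(U')$ be the largest number of faces in a chain $C_1\subsetneq\dots\subsetneq C_m$ of unramified faces which all attain it. Covers with no unramified face are ignored.

\begin{theorem}\label{thm:Brauer}
Let $\br\subset\Br U$ be any finite subgroup with $U(F)_\br\neq\emptyset$. Let $(b,m)$ be the lexicographic maximum of $(b(U'),m(U'))$ over all covers. Then there exists $c>0$ such that
$$N(U,H,\br,B)\sim cB^{a(L)}(\log B)^{b-1}(\log\log B)^{m-1},\quad\text{as }B\to\infty.$$
Moreover, there is a thin set $Z\subset U(F)$ such that the points of $U(F)_\br\setminus Z$ satisfy a formula of the same shape with $(b,m)=(b(U),m(U))$.
\end{theorem}

The method is not confined to Brauer groups. Let $V$ be a smooth projective variety over $F$ with an action of $T[n]$. The fibre of $(T\times V)/T[n]\to T/T[n]=T$ over $t$ is the twist $V_t$ of $V$ by the torsor of $n$-th roots of $t$. Diagonal hypersurfaces with monomial coefficients arise in this way.

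\begin{theorem}\label{thm:twists}
Let $Y\to T$ be the fibre product of $(T\times V)/T[n]$ and finitely many Brauer--Severi schemes over $T$. Suppose that $Y_t(\mathbf{A}_F)\ne\emptyset$ for some $t\in T(F)$. Then there exist $c>0$, rational numbers $a>0$ and $b$, and an integer $m\ge1$, such that
$$\#\{t\in T(F):H(t)\le B,\ Y_t(\mathbf{A}_F)\neq\emptyset\}\sim cB^a(\log B)^{b-1}(\log\log B)^{m-1}.$$
\end{theorem}

The exponents are given in \S\ref{sec:setup}. Multiple fibres over the boundary are allowed.

\subsection{Loughran's conjecture}
When $L=-K_X$ we have $a(L)=1$ and $b(U,C_L)=\rho(X)-\Delta_X(\br)$. This leads to a criterion.

\begin{corollary}\label{cor:conj}
In Theorem \ref{thm:Brauer}, let $L=-K_X$. Then \eqref{eq:conj} holds on some dense open subset of $X$ if and only if $(b,m)=(\rho(X)-\Delta_X(\br),1)$. This is always the case if $\rho(X)=1$.
\end{corollary}

For anisotropic $T$ and algebraic $\br$, the residue orders do not depend on the cover and $b(U',C')=\sum_{D\in\supp C'}1/|\partial_D(\br)|$, so we recover Loughran's theorem. In Theorem \ref{thm:constant} we extend his formula for the leading constant to all $T$ and $\br$, for the count outside $Z$, provided that $C_L$ is the only face attaining $b(U)$. In the remaining cases we obtain $c$ only as a limit. We give no error terms, and we do not treat Brauer group elements which ramify inside $U$.

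\subsection{Some applications}
Heights in these examples are anticanonical.

Let $E/\QQ$ be a cyclic cubic field with Galois group $\langle\sigma\rangle$, and consider the transcendental class $\mathrm{cores}_{E/\QQ}(x,\sigma x)$ on $\mathrm{R}_{E/\QQ}\Gm\subset\PP^3$. Its residues along the two boundary components have order $2$, so its counting function is asymptotic to $cB/\log B$.

Next let $d\in F^*$ be a non-square and consider the conics
$$x_0^2-tx_1^2=(u^2-d)x_2^2,\qquad (t,u)\in\PP^1\times\PP^1.$$
The torus $\{t\neq0,\infty,\ u^2\neq d\}$ is neither split nor anisotropic. The two rays of $C_L$ and $C_L$ itself have $b(U,\cdot)=0,\frac12,\frac12$, whereas the cover $t=s^2$ has $b(U')=1$. The number of conics with a rational point is therefore asymptotic to $cB$, and to $c'B(\log\log B)/(\log B)^{1/2}$ outside a thin set.

Finally, Theorem \ref{thm:twists} applies to the families of \cite{KPSS} and \cite{BLS,Wil}, over any number field.

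\subsection*{Outline of the paper}
In \S\ref{sec:local} we describe a class of local conditions which covers both theorems, and \S\ref{sec:analytic} collects the analytic tools. The main work is in \S\ref{sec:quasi}, where we count points in boxes on quasi-trivial tori. The use of linked variables there goes back to Heath-Brown \cite{HB}, Fouvry--Kl\"uners \cite{FK} and Friedlander--Iwaniec \cite{FI}, and the principle that unlinked terms correspond to Brauer classes is taken from \cite{CKR}. On a non-split torus a prime also interacts with its own conjugates, which produces spin symbols in the sense of \cite{FIMR}. We avoid summing spins over primes by showing that each variable may be assumed to have three large prime factors. In \S\ref{sec:counting} we sum over the boxes and study the leading constant.

\subsection*{Notation}
Varieties are geometrically integral. We write $X_*$ for the geometric cocharacter lattice of $T$, and $X^*(T)$ for the group of characters defined over $F$. The primitive generator of a ray corresponding to a boundary component $D$ is $e_D$. The absolute Galois group of $k$ is $\Gal_k$. Throughout, $S$ is a finite set of places of $F$. Primes and ideals of extensions of $F$ are taken in rings of $S$-integers, and ``degree one'' is relative to $F$. The absolute norm is $\N$, and $q_v=\N v$. For a vector $y$ we write $|y|$ for the sum of its coordinates. The letter $\kappa$ denotes a small positive constant which may change from line to line.

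\section{Brauer groups and local conditions on tori}\label{sec:local}
\subsection{Kummer systems}
Let $n\geq1$ and let $K/F$ be a finite Galois extension with group $\g$ which splits $T$ and contains $\mu_n$. Let $S$ contain the archimedean places, those dividing $n$ and those ramified in $K$. The map $[n]:T_K\to T$ is Galois with group $G=T[n]\rtimes\g$, and is \'etale over $\OO_{F,S}$. A point $t\in T(k)$ gives a homomorphism $\varrho_t:\Gal_k\to G$, whose conjugacy class depends only on $t$ modulo $n$-th powers.

For $e\in X_*$, let $\g_e$ be its stabiliser, $F_e$ its field of definition and $G_e=T[n]\rtimes\g_e$. Let $v\notin S$. A cocharacter of $T_{F_v}$ amounts to an orbit $\g e$ together with a degree one prime $w\mid v$ of $F_e$. Given a uniformiser $\pi$, each $t\in T(F_v)$ can be written uniquely as $t_1e(\pi)$, for such a cocharacter and some $t_1\in T(\OO_v)$. We say that $t$ has \emph{type} $e$ at $w$. The reduction of $t_1$ has a Frobenius class $\Frob_w(t_1)\subset G_e$.

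\begin{definition}
A collection $\Omega$ of subsets $\Omega_v\subset T(F_v)$, one for each place, is a \emph{Kummer system} if there exist $n,K,S$ as above and conjugation invariant sets $Z_e\subset G_e$, compatible with the action of $\g$, such that:
\begin{itemize}
\item[(K1)] every $\Omega_v$ is stable under multiplication by $n$-th powers;
\item[(K2)] $Z_0=G$;
\item[(K3)] for $v\notin S$ and any uniformiser $\pi$, we have $t_1e(\pi)\in\Omega_v$ if and only if $\Frob_w(t_1)\subset Z_e$.
\end{itemize}
We write $T(F)_\Omega$ for the set of rational points which lie in every $\Omega_v$.
\end{definition}

Each $\Omega_v$ is open and closed by (K1). We are free to enlarge $n,K$ and $S$, so an intersection of two Kummer systems is again one.

\begin{lemma}\label{lem:Brauer}
Let $\br\subset\Br T$ be a finite subgroup. For suitable $n$, the evaluation maps of the elements of $\br$ are invariant under $n$-th powers. The sets $T(F_v)_\br$ form a Kummer system in which $Z_e$ is a normal subgroup, and $G_e/Z_e$ is dual to the group of residues along $s=0$ of the pull-back of $\br$ by $T_{F_e}\times\Gm\to T$, $(t,s)\mapsto te(s)$.
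\end{lemma}
\begin{proof}
Let $r=|\br|$ and lift $\beta\in\br$ to $\HH^2(T,\mu_r)$. Pull-back by $[r]$ kills $\HH^i(\overline T,\mu_r)$ for $i>0$. The Hochschild--Serre spectral sequence for the tower of maps $[n]:T_K\to T$ therefore shows that the lift comes from $\HH^2(G,\mu_r)$, for suitable $n$ and $K$. Its value at $t$ is then the pull-back by $\varrho_t$, which proves the first claim.

Enlarge $S$ so that $r$ is an $S$-unit and $\br$ extends over $\OO_{F,S}$. The residue $\partial_e\beta$ in the statement lies in $\HH^1(T_{\OO_{F_e,S}},\ZZ/r\ZZ)$. It is thus a character of $T[r]\rtimes\Gal_{F_e}$ of order dividing $r$, unramified outside $S$ on the second factor. By Hermite's theorem, one choice of $n$ and $K$ makes every $\partial_e\beta$ factor through $G_e$. The $\OO_v$-point $(t_1,\pi)$ of $T\times\mathbb A^1$ meets $s=0$ transversally, so functoriality of residues gives $\inv_v\beta(t_1e(\pi))=\partial_e\beta(\Frob_w(t_1))$. Now take $Z_e=\bigcap_\beta\ker\partial_e\beta$.
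\end{proof}

\begin{lemma}\label{lem:twists}
For $V$ as in Theorem \ref{thm:twists}, the sets $\{t\in T(F_v):V_t(F_v)\neq\emptyset\}$ form a Kummer system.
\end{lemma}
\begin{proof}
The fixed locus $V^e$ of $e(\mu_n)$ is smooth and projective over $F_e$, and there are finitely many such loci. Enlarge $K$ so that all their geometric components are defined over $K$, and enlarge $S$ so that everything has good reduction. Let $Z_e$ consist of the elements of $G_e$ which stabilise some geometric component of $V^e$. Then (K1) and (K2) are clear.

Let $t=t_1e(\pi)$. The inertia group at $v$ has image $e(\mu_n)$ under $\varrho_t$. Hence a point of $V_t(F_v)$ reduces to a point of $V^e$ fixed by the twisted Frobenius, so $\Frob_w(t_1)\subset Z_e$. Conversely, if this holds and $S$ is large enough, then the Lang--Weil estimates and Hensel's lemma give an $F_v$-point of $(V^e)_{t_1}=(V^e)_t\subset V_t$.
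\end{proof}

\subsection{Monodromy groups}\label{sec:monodromy}
Fix a Kummer system $\Omega$. For $t\in T(F)$ let $P_t=\varrho_t(\Gal_F)$. This is a subgroup of $G$ which surjects onto $\g$, and we always consider such subgroups $P$ up to conjugation by $T[n]$. Put
$$\delta_e(P)=\frac{|P\cap Z_e|}{|P\cap G_e|},\qquad \E(P)=\{e\in X_*\setminus 0: e(\mu_n)\subset P,\ \delta_e(P)>0\}.$$

Let $J$ be a finite set of $\g$-orbits in $X_*\setminus0$, with representatives $e_\alpha$ for $\alpha\in J$. We abbreviate the subscript $e_\alpha$ to $\alpha$, and set
$$E=\prod_{\alpha\in J}F_\alpha,\qquad Q=\mathrm R_{E/F}\Gm,\qquad \iota:Q\to T,\quad x\mapsto\prod_\alpha\N_{F_\alpha/F}e_\alpha(x_\alpha).$$
The group $A_J=\iota(Q[n])$ is generated by the $e(\mu_n)$ with $\g e\in J$. An element $x\in\OO_{E,S}$, or the ideal $\x=(\x_\alpha)$ which it generates, is called \emph{simple} if $\N_{E/F}\x$ is squarefree. We use the same word for ideals of other extensions of $F$.

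\begin{lemma}\label{lem:monodromy}
\begin{enumerate}
\item If $t\in T(F)_\Omega$ has type $e\neq0$ at some prime, then $e\in\E(P_t)$.
\item Every $\E(P)$ contains $nX_*\setminus0$.
\item Let $x$ be simple with all $\x_\alpha\neq(1)$, and let $t\in T(F)$ lie in $T(\OO_v)$ for all $v$ below $\x$. Then $P_{t\iota(x)}=A_JP_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $t$ has type $e$ at $w$, then $\varrho_t$ maps an inertia group at $w$ onto $e(\mu_n)$, and maps a Frobenius lift which fixes $\pi^{1/n}$ into $\Frob_w(t_1)$. This gives (1). As $P_{t\iota(x)}\cap T[n]$ is $\g$-stable, it also shows that $A_J\subset P_{t\iota(x)}$. This gives (3), since $\varrho_t$ and $\varrho_{t\iota(x)}$ agree modulo $A_J$. By the theorems of Chebotarev and Lang, every conjugacy class of $G_e$ has the form $\Frob_w(t_1)$. Thus (K1)--(K3) force $Z_{ne}=G_{ne}$, which gives (2).
\end{proof}

Let $w\mid v$ be a degree one prime of $F_\alpha$ with Frobenius $\sigma\in\Gal_{F_\alpha}$. Lang's theorem gives an isomorphism $x\mapsto\zeta_x$ from $(\OO_E/v)^*$ modulo $n$-th powers to $Q[n]/(\sigma-1)$. For $t\in T(F)\cap T(\OO_v)$, the indicator function of $\Frob_w(t\iota(x))\subset Z_\alpha$ is
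\begin{equation}\label{eq:fw}
f_{t,w}(x)=\mathbf 1_{Z_\alpha}\big(\iota(\zeta_x)\varrho_t(\sigma)\big).
\end{equation}
Since (K3) holds for every uniformiser, this does not depend on the coordinate $x\bmod w$, which we may therefore allow to vanish. If $x$ is simple and $w\mid x$, then $t\iota(x)\in\Omega_v$ if and only if $f_{t,w}(x)=1$.

\section{Hecke $L$-functions, sieves and cones}\label{sec:analytic}
\subsection{Hecke $L$-functions}
We view class functions on Galois groups as functions of primes, via Frobenius. Fix a number field $k$. Among its finite order Hecke characters whose conductor has norm at most $q$, at most one has an $L$-function with a real zero exceeding $1-\kappa/\log 2q$ (Landau--Page). Such a zero is at distance $\gg_\eps q^{-\eps}$ from $1$ (Siegel). See \cite{Fog} for these facts over number fields.

\begin{lemma}\label{lem:SW}
Let $g$ be a class function on a fixed finite Galois group $\Gal(K'/k)$, and let $A>0$. Let $\psi$ be a Hecke character of $k$ which is trivial on the diagonal $\RR_{>0}$, whose archimedean components lie in a fixed finite set, and whose conductor has norm at most $(\log z)^A$. Then
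$$\sum_{\N w\le z}g(w)\psi(w)=\mu\operatorname{Li}(z)+O_A(z(\log z)^{-A}).$$
Here $\mu$ is the mean of $g\psi$ if $\psi$ is a character of $\Gal(K'/k)$, and $\mu=0$ otherwise.
\end{lemma}
\begin{proof}
For $g=1$ this is the Siegel--Walfisz theorem for Hecke characters \cite{Mit,Gol}. In general, Artin induction reduces us to this case for the characters $\eta\cdot(\psi\circ\N_{k'/k})$, with $k\subset k'\subset K'$ and $\eta$ a linear character of $\Gal(K'/k')$. By class field theory, these are non-trivial unless $\psi$ factors through $\Gal(K'/k)$.
\end{proof}

Now let $K'/k$ vary over Galois extensions of bounded degree. Suppose that $\lambda\geq2+\log|\mathrm{disc}\,K'|$ and that $\zeta_{K'}$ has no zero in $(1-1/\lambda,1)$. If $|g|\le1$ has mean $\mu$, then partial summation in the Chebotarev theorem of Thorner and Zaman \cite[Thm.~1.1]{TZ} gives
\begin{equation}\label{eq:Mertens}
\sum_{z<\N w\le z'}\frac{g(w)}{\N w}=\mu\log\frac{\log z'}{\log z}+O(1),\qquad z'\geq z\geq e^\lambda.
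\end{equation}

\subsection{A weighted sieve}
\begin{lemma}\label{lem:sieve}
Let $\mathcal P$ be a set of primes of $F$ of norm at most $z$. For $v\in\mathcal P$ let $u_v:\OO_E/v\to[0,1]$ have mean $1-h_v$, where $h_v\ll1/q_v$. Then $\prod_vu_v$ has a majorant $\nu$ on $\OO_E$ of mean $\ll\exp(-\sum_vh_v)$. It is a sum of $O(z^2)$ functions bounded by $1$, each periodic modulo a product of primes of $\mathcal P$ of norm at most $z^2$.
\end{lemma}
\begin{proof}
Discard the $O(1)$ primes with $h_v>1/2$. Let $\lambda_\dd$, for $\N\dd\le z$, be Selberg's weights for the densities $h_v$, and put $\nu=\sum\lambda_\dd\lambda_{\dd'}\prod_{v\mid\dd\dd'}(1-u_v)$. Then $\nu(x)$ is the expected value of Selberg's square for independent events of probabilities $1-u_v(x)$, so it is a majorant. Its mean is the usual main term of Selberg's sieve.
\end{proof}

\subsection{Sums over cones}\label{sec:cones}
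Let $\A$ be a finite set, $\Lambda$ a linear map on $\RR^\A$, and $\delta_\alpha\in(0,1]\cap\QQ$ for $\alpha\in\A$. Assume that $C=\{y\in\RR_{\geq0}^\A:\Lambda y=0\}$ is non-zero. For a non-zero face $C'$ put $b(C')=\dim C'-\sum_{\alpha\in\supp C'}(1-\delta_\alpha)$. Let $b$ be the maximum of these numbers, call the faces attaining it \emph{critical}, and let $m$ be the largest number of faces in a chain of critical faces. Put
$$\M(\ell)=e^\ell(2+\ell)^{b-1}(\log(2+\ell))^{m-1},\qquad\omega(u)=\min(1,\max(0,u)).$$

\begin{lemma}\label{lem:cone}
Let $r,A\ge1$ and let $0<\eps<1/2$ be rational.
\begin{enumerate}
\item The sum of $e^{|y|}\prod_\alpha(1+y_\alpha)^{\delta_\alpha-1}$ over all $y\in\ZZ_{\geq0}^\A$ with $\|\Lambda y\|\le r$ and $|y|\le\ell$ is $\ll r^{O(1)}\M(\ell)$.
\item The terms with a coordinate in $[A,\ell^\eps]$ contribute $\ll_r(A^{-\kappa}+\eps+o(1))\M(\ell)$, as $\ell\to\infty$.
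\item For each non-zero face $C'$, with support $J$, there exists $c_\eps(C')\geq0$ such that
$$v_\eps(s):=\int_{y\in C',\,|y|=s}\prod_{\alpha\in J}\omega(y_\alpha-s^\eps)y_\alpha^{\delta_\alpha-1}\,\mathrm dy=(c_\eps(C')+o(1))s^{b-1}(\log s)^{m-1}.$$
It is zero if $C'$ is not critical, and positive if $C'$ is the largest member of a chain of $m$ critical faces.
\end{enumerate}
\end{lemma}
\begin{proof}
By Hoffman's bound \cite{Hof}, any $y\geq0$ lies within $O(\|\Lambda y\|)$ of $C$. At the cost of a factor $r^{O(1)}$, we may thus replace the sums over $|y|=s$ by integrals over slices of $C$. Subdivide $C$ barycentrically. A piece corresponds to a complete flag of non-zero faces $C_1\subset\dots\subset C_d$, and consists of the points $y=\sum s_iu_i$ with $s_i\geq0$, where $u_i$ is a fixed interior point of $C_i$ with $|u_i|=1$. Define $\tau_i\geq0$ by
$$1+s_i+\dots+s_d=\exp(\tau_i+\dots+\tau_d).$$
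This quantity is comparable to $1+y_\alpha$ when $i$ is the first index with $\alpha\in\supp C_i$. Hence the integral of $\prod(1+y_\alpha)^{\delta_\alpha-1}$ over the slice $|y|=s$ of this piece is comparable to
\begin{equation}\label{eq:flag}
(1+s)^{b-1}\int_{\tau_1+\dots+\tau_d=\log(1+s)}\exp\Big(-\sum_i(b-b(C_i))\tau_i\Big)\mathrm d\tau.
\end{equation}
At most $m$ of the $C_i$ are critical, which proves (1).

In (2) we may assume that $s\asymp\ell$. For some $i$, the sum $\tau_i+\dots+\tau_d$ then lies between $\log A-O_r(1)$ and $\eps\log s+O_r(1)$. If no $C_j$ with $j\geq i$ is critical, we gain a factor $A^{-\kappa}$ in \eqref{eq:flag}. Otherwise some critical $C_j$ has $\tau_j\le\eps\log s+O_r(1)$. We then gain $\eps+o(1)$ if the flag has a second critical face, and a power of $s$ if it does not.

For (3) we use the flags of $C'$. On the support of the integrand $\tau_d\geq\eps\log s-O(1)$. Thus $v_\eps(s)\ll s^{b-1}(\log s)^{m-1}$, with a power saving if $C'$ is not critical. Given a chain as in the statement, refine it to a flag. The region where $\tau_d\geq\frac12\log s$, and $\tau_i\le1$ for $C_i$ outside the chain, gives the matching lower bound. It remains to see that the limit exists. As $v_\eps(s)$ is the volume of the fibre of a semialgebraic family, it is a polynomial in globally subanalytic functions of $s$ and their logarithms \cite{CLR}. Such functions have convergent Puiseux expansions at infinity. So $v_\eps(s)$ is either eventually zero or asymptotic to a multiple of $s^p(\log s)^j$, for some $p$ and $j$.
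\end{proof}

\section{Counting on quasi-trivial tori}\label{sec:quasi}
We keep the notation of \S\ref{sec:monodromy}. Take $S$ so large that $\OO_{k,S}$ is principal for all $F\subset k\subset K$. We also take $S$, and a multiple $n'$ of $n$, large enough for Lemma \ref{lem:reciprocity} below. These requirements depend only on $J,n$ and $K$. Let $\U$ be the group of $n'$-th powers in $\OO_{E,S}^*$ and let $E_S=E\otimes_F\prod_{v\in S}F_v$. Embedding $\RR_{>0}$ diagonally at the archimedean places of each $F_\alpha$, we obtain
$$\G:=E_S^*/\U\cong\RR^J\times\G^1,\qquad x\mapsto(y(x),x^1),$$
where $\G^1$ is compact and $y_\alpha(x)=\log\N\x_\alpha$ for $x\in E^*$.

\subsection{A uniform upper bound}
\begin{theorem}\label{thm:upper}
Let $t\in T(F)$, let $q$ be the product of the $q_v$ with $v\notin S$ and $t\notin T(\OO_v)$, and let $\delta_\alpha=\delta_\alpha(A_JP_t)$. Let $y\in[1,\infty)^J$. Consider the simple $x\in E^*/\U$ with $1<\N\x_\alpha\le e^{y_\alpha}$ for all $\alpha$, such that $t\in T(\OO_v)$ and $t\iota(x)\in\Omega_v$ for all $v$ below $\x$. Uniformly in $t$ and $y$, their number is
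$$\ll_\eps q^\eps\prod_{\alpha\in J}e^{y_\alpha}y_\alpha^{\delta_\alpha-1}.$$
\end{theorem}
\begin{proof}
We use induction on $k=|J|$, the case $k=0$ being trivial. Order $J$ so that $y_1\geq\dots\geq y_k$, and put $y_{k+1}=1$ and $t_j=t\iota(x_{j+1},\dots,x_k)$. By Lemma \ref{lem:monodromy} we have
\begin{equation}\label{eq:same}
A_{\{1,\dots,j\}}P_{t_j}=A_JP_t.
\end{equation}
Consider a set of $x$ on which $\x_l$ takes at most $R$ values. Fixing $x_l,\dots,x_k$ and applying the induction hypothesis to $t_{l-1}$, we see that it contributes
\begin{equation}\label{eq:absorb}
\ll_\eps Re^{-y_l}(qe^{ky_l})^\eps y_l^k\prod_\alpha e^{y_\alpha}y_\alpha^{\delta_\alpha-1}.
\end{equation}
Taking $l=k$ settles the case $e^{y_k}\le q$, so assume that $q<e^{y_k}$.

We first deal with exceptional zeros. Let $K_j$ be the field cut out by $\varrho_{t_j}$, an abelian extension of $K$, and let $\eta$ be a character of $\Gal(K_j/K)$. If $l>j$ and $v$ lies below $\x_l$, then the inertia groups above $v$ are the conjugates of $e_l(\mu_n)$. So $\eta$ is ramified either above all such $v$ or above none. If $l$ is the first index for which it is ramified, then its conductor has norm $e^{O(y_l)}$. If there is no such index, then the norm is $\ll q^{O(1)}$. For each $l$ there is at most one exceptional character of $K$ with conductor of norm $e^{O(y_l)}$, in the sense of Landau--Page. Discard those $x$ for which it is ramified above every $v$ below $\x_l$. By the divisor bound this removes $O(e^{y_l/2})$ ideals $\x_l$, which is acceptable by \eqref{eq:absorb}. For the remaining $x$, the theorems of Landau--Page and Siegel show that \eqref{eq:Mertens} applies to $K_j$ with $\lambda\ll_\eps y_{j+1}q^\eps$.

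Put $z_j=e^{\kappa y_j}$, and fix values of $x_{j+1},\dots,x_k$ which occur among the remaining $x$. Let $\mathcal P_j$ be the set of $v\notin S$ with $z_{j+1}<q_v\le z_j$ and $t_j\in T(\OO_v)$. Define a function $u_v$ of $x'=(x_1,\dots,x_j)\bmod v$ as follows. It is $1$ if $x'$ is a unit, it is $f_{t_j,w}(x')$ if $x'$ vanishes at just one prime $w$ and $w$ has degree one, and it is $0$ otherwise. Thus $u_v=1$ on the points being counted, and
$$h_v=\frac1{q_v}\sum_{\alpha\le j}\ \sum_{w\mid v}\big(1-\mathrm{mean}(f_{t_j,w})\big)+O(q_v^{-2}),$$
where $w$ runs over degree one primes of $F_\alpha$. By \eqref{eq:fw} and \eqref{eq:same}, the map $w\mapsto\mathrm{mean}(f_{t_j,w})$ is a class function on $\Gal(K_j/F_\alpha)$ with mean $\delta_\alpha$. The primes dividing $q$ and those of norm between $z_{j+1}$ and $e^\lambda$ have reciprocal sum $O(\eps\log q)+O_\eps(1)$. Hence \eqref{eq:Mertens} and Lemma \ref{lem:sieve} give a majorant $\nu_j$ whose mean over $x'$ is at most
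$$M_j=O_\eps(q^{O(\eps)})\prod_{\alpha\le j}(y_j/y_{j+1})^{\delta_\alpha-1}.$$
Put $\nu_j=0$ for all other values of $x_{j+1},\dots,x_k$.

As $\G^1$ is compact, we may take each $x_j$ in a cube of volume $\asymp e^{y_j}$ in the lattice $\OO_{F_j}$. We average $\nu_1\cdots\nu_k$ over these cubes, starting with $x_1$. At the $j$-th step, $\nu_j\cdots\nu_k$ is a sum of $O(z_j^{2k})$ bounded functions of $x_j$ of period at most $z_j^{2k}$. For small $\kappa$, we may therefore replace the cube by the profinite completion of $\OO_{F_j}$ with an error $O(z_j^{-1})$, and this is $\ll M_j\cdots M_k$. Since $\mathcal P_j$ is disjoint from the later sets of primes, the mean over $x_1,\dots,x_j$ now factorises, and we may replace $\nu_j$ by $M_j$. The average is thus $\ll M_1\cdots M_k\ll q^{O(\eps)}\prod_\alpha y_\alpha^{\delta_\alpha-1}$.
\end{proof}

\subsection{Equidistribution}
For the rest of this section fix $t\in T(\OO_{F,S})$ such that $\delta_\alpha=\delta_\alpha(A_JP_t)>0$ for all $\alpha\in J$. Let $K'$ be the field cut out by $\varrho_t$, which is unramified outside $S$. Let $f$ be the indicator function of the simple $x$ with $t\iota(x)\in\Omega_v$ for all $v\notin S$. On simple elements we have $f(x)=\prod_{w\mid x}f_{t,w}(x)$.

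\begin{theorem}\label{thm:box}
There is a continuous function $\Psi_t\geq0$ on $\G^1$, with $\Psi_t(1)>0$, such that for all $\Phi\in C_c(\RR^J\times\G^1)$ and $\eps>0$ we have
$$\sum_{x\in E^*/\U}f(x)\Phi(y(x)-y,x^1)=\Big(\int\Phi(u,g)e^{|u|}\Psi_t(g)\,\mathrm du\,\mathrm dg+o(1)\Big)\prod_{\alpha\in J}e^{y_\alpha}y_\alpha^{\delta_\alpha-1},$$
as $Y=\max y_\alpha\to\infty$ with $\min y_\alpha\geq Y^\eps$. Here $\mathrm dg$ is the Haar probability measure.
\end{theorem}

By Theorem \ref{thm:upper} and Arzel\`a--Ascoli, this is automatically uniform over bounded equicontinuous families of $\Phi$ with a common compact support. The proof is given in \S\ref{sec:proofbox}, after some preparation.

\subsection{Power residue symbols}
Let $F\subset k\subset K$ and let $\chi$ be a $\Gal_k$-invariant character of $\mu_n$. For $x\in k^*$ and an ideal $\dd$ coprime to $x$, let $(x/\dd)_{k,\chi}$ be the value at $\dd$ of the character $\sigma\mapsto\chi(\sigma(x^{1/n})/x^{1/n})$ of $\Gal_k$. If $\chi$ has order $r$, then $\mu_r\subset k$ and this is an $r$-th power residue symbol.

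Let $\Theta=\Hom_F(E,K)$, and write $x_j$ for the image of $x\in E$ under $j\in\Theta$, so that $Q[n]=\mu_n^\Theta$. A \emph{colour} is a pair $\cc=(i,\chi)$, where $i\in\Theta$ and $\chi=(\chi_j)$ is a character of $Q[n]$ with $\chi_i=1$. It is \emph{trivial} if $\chi=1$. We work with one colour from each $\g$-orbit, chosen so that $i$ is the inclusion of some $F_\alpha$ in $K$, and let $F_\cc\supset F_\alpha$ be its field of definition. For an ideal $\dd$ of $F_\cc$ put
$$\theta_\cc(x,\dd)=\prod_j(x_j/\dd)_{F_\cc j(E),\chi_j},$$
where $j$ runs over representatives for the orbits of $\Gal(K/F_\cc)$ on $\Theta\setminus\{i\}$.

A \emph{coloured prime} is a colour $\cc$ together with a degree one prime $\p$ of $F_\cc$. In the notation of \eqref{eq:fw}, the coloured primes above $w$ correspond to the pairs $(i,\chi)$ fixed by $\sigma$. Decomposing $\Theta$ into $\sigma$-orbits shows that $\theta_\cc(x,\p)=\chi(\zeta_x)$. We thus obtain, once each, all characters of $(\OO_E/v)^*$ of order dividing $n$ which do not involve $x\bmod w$. Fourier inversion gives
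\begin{equation}\label{eq:Fourier}
\begin{split}
f_{t,w}(x)&=\sum_{(\cc,\p):\ \p\mid w}g_\cc(\p)\theta_\cc(x,\p),\\
g_\cc(\p)&=\frac1{|Q[n]|}\sum_{\zeta\in Q[n]}\mathbf 1_{Z_\alpha}\big(\iota(\zeta)\varrho_t(\Frob_\p)\big)\overline{\chi(\zeta)}.
\end{split}
\end{equation}
Each $g_\cc$ is a class function on $\Gal(K'/F_\cc)$. Write $g_1(w)$ for the coefficient of the trivial colour. It has mean $\delta_\alpha$, and $|g_\cc(\p)|\le g_1(w)\le1$.

We call $\cc$ and $\cc'$ \emph{linked} if they have conjugates $(i,\chi)$ and $(i',\chi')$ with $\chi_{i'}\chi'_i\neq1$. A colour may be linked to itself. For $d\in F_\cc^*$, let $\tilde d\in E^*$ have component $\N_{F_\cc/F_\alpha}d$ at $\alpha$ and $1$ elsewhere. The next lemma is proved by the usual argument for bilinear sums of residue symbols (cf.\ \cite{FIMR,KR}).

\begin{lemma}\label{lem:bilinear}
Let $\cc$ and $\cc'$ be linked. Let $\dd=(d)$ and $\dd'=(d')$ run over simple ideals of $F_\cc$ and $F_{\cc'}$, with chosen generators, such that $\N\dd\le R$, $\N\dd'\le R'$ and the norms to $F$ are coprime. For any coefficients bounded by $1$ we have
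$$\sum_{\dd,\dd'}u_\dd u'_{\dd'}\,\theta_\cc(\tilde d',\dd)\theta_{\cc'}(\tilde d,\dd')\ll RR'\min(R,R')^{-\kappa}(\log 2RR')^{O(1)}.$$
\end{lemma}
\begin{proof}
By symmetry assume that $R\le R'$. The field factors $k$ of $F_\cc\otimes_FF_{\cc'}$ correspond to the orbits of pairs of conjugates $(i,\chi),(i',\chi')$. Compatibility of residue symbols with norms gives $\theta_\cc(\tilde d',\dd)=\prod_k(d'/\dd)_{k,\chi_{i'}}$, and similarly for the other factor. Split the sum according to the classes of $d$ and $d'$ modulo $n$-th powers at the places above $S$. By power reciprocity, the product of the two symbols is then a constant multiple of
$$\eta_\dd(d')=\prod_k(d'/\dd)_{k,\chi_{i'}\chi'_i}.$$
This is a character of $\OO_{F_{\cc'}}$ modulo $\N_{F_\cc/F}\dd$, which we extend by zero. For $\p\mid\dd$ above $v$ we have $\OO_{F_{\cc'}}/v\cong\prod_k\OO_k/\p\OO_k$. As the colours are linked, $\eta_\dd$ is therefore non-trivial at every such $v$. In particular $\eta_{\dd_1}\overline{\eta_{\dd_2}}$ is non-principal unless $\N\dd_1=\N\dd_2$, which holds for $O(R^{3/2})$ pairs.

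Multiplying by $n$-th powers of $S$-units, we may assume that the $d'$ lie in a cube of volume $O(R')$ about the origin of $\OO_{F_{\cc'}}$. Let $r=3[F_{\cc'}:\QQ]$. By H\"older's inequality, the $r$-th power of our sum is
$$\ll R^{r-1}\sum_x|\gamma(x)|\Big|\sum_\dd\epsilon_\dd\eta_\dd(x)\Big|,\qquad|\epsilon_\dd|\le1,$$
where $x$ runs over a cube of side $\asymp R'^3$ and $|\gamma(x)|$ is at most the number of representations $x=d_1'\cdots d_r'$. We have $\sum|\gamma(x)|^2\ll R'^r(\log2R')^{O(1)}$. Each $\eta_{\dd_1}\overline{\eta_{\dd_2}}$ has period at most $R^2$, so
$$\sum_x\Big|\sum_\dd\epsilon_\dd\eta_\dd(x)\Big|^2\ll R'^r(R^{3/2}+R^4/R'^3)\ll R'^rR^{3/2}.$$
Cauchy's inequality now gives the result, with $\kappa=1/(4r)$.
\end{proof}

Let $\mathfrak X$ be the finite group of $\g$-invariant matrices $\chi=(\chi_{ij})_{i,j\in\Theta}$ of characters of $\mu_n$ with $\chi_{ii}=1$ and $\chi_{ij}\chi_{ji}=1$. The rows of $\chi$ give one colour for each $\alpha$, defined over $F_\alpha$. We write $g_\chi(w)$ and $\theta_\chi(x,w)$ for the corresponding functions.

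\begin{lemma}\label{lem:reciprocity}
Let $\chi\in\mathfrak X$. For suitable $n'$ and all large $S$, there is a function $\epsilon_\chi$ on $E_S^*/E_S^{*n'}$ with $\epsilon_\chi(1)=1$, such that $\prod_{w\mid x}\theta_\chi(x,w)=\epsilon_\chi(x)$ for all simple $x$.
\end{lemma}
\begin{proof}
Embed $Q$ in the affine space $\mathbb A=\mathrm R_{E/F}\mathbb A^1$. By homotopy invariance \cite[Prop.~8.6]{Ros}, the residue complex
$$\Br F(\mathbb A)\to\bigoplus_{D\in\mathbb A^{(1)}}\HH^1(F(D),\QQ/\ZZ)\to\bigoplus_{D\in\mathbb A^{(2)}}\HH^0(F(D),\QQ/\ZZ(-1))$$
is exact. The open stratum of the boundary divisor indexed by $\alpha$ is the torus over $F_\alpha$ with coordinates $x_j$, $j\neq i$. The $i$-th row of $\chi$ defines a character of its fundamental group, trivial on the section given by the identity. Its value on the Frobenius of $x\bmod w$ is $\theta_\chi(x,w)$. The secondary residue of these characters along $x_i=x_j=0$ may be computed over $\overline F$, where it is $\chi_{ij}\chi_{ji}=1$. Hence they are the residues of some $\beta\in\Br Q$, and we may arrange that $\beta(1)=0$. By global reciprocity and Lemma \ref{lem:Brauer} applied to $Q$, we may take $\epsilon_\chi(x)=\exp(-2\pi\mathrm i\sum_{v\in S}\inv_v\beta(x))$.
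\end{proof}

\subsection{Proof of Theorem \ref{thm:box}}\label{sec:proofbox}
By Theorem \ref{thm:upper} and Stone--Weierstrass, we may assume that $\Phi(u,g)=\psi_0(g)\prod\Phi_\alpha(u_\alpha)$, with $\psi_0$ a character and $\Phi_\alpha\in C_c^\infty(\RR)$. Choose a generator $d_\p$ of each coloured prime and expand $f$ using \eqref{eq:Fourier}. The sum now runs over $u\in\OO_{E,S}^*/\U$ and finite sets of coloured primes above distinct primes of $F$, with $x=u\prod\tilde d_\p$.

We shall use the following consequence of Lemma \ref{lem:bilinear}. Suppose that, once all other data are fixed, two products $\dd,\dd'$ of primes of linked colours $\cc,\cc'$ run over ideals of norm at least $Y^A$, independently apart from coprimality and the weight $\Phi$. Then these terms contribute
\begin{equation}\label{eq:typeII}
\ll e^{|y|}Y^{O(1)-\kappa A},
\end{equation}
which is negligible for large fixed $A$. Indeed, restrict to dyadic ranges $\N\dd\asymp R$ and $\N\dd'\asymp R'$, which leaves $\ll e^{|y|}Y^{O(1)}/RR'$ choices for the other data. Fourier inversion separates the variables in $\Phi$. By multiplicativity, the only remaining factor which involves both variables is the one in Lemma \ref{lem:bilinear}.

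Let $z=\exp(Y^\eta)$, where $\eta>0$ is small in terms of $\eps$ and the $\delta_\alpha$. Call a prime \emph{large} if its norm exceeds $z$, and \emph{small} otherwise. Order the primes of each field by norm, breaking ties arbitrarily.

\subsubsection{The large primes}
Partition the terms according to the set of linked pairs of colours which are carried by two distinct large primes. If this set is non-empty, choose a pair $\cc,\cc'$ in it. Apply \eqref{eq:typeII} to the last primes of colours $\cc$ and $\cc'$. When $\cc=\cc'$ we use the last two primes of this colour, summing over them in both orders and dividing by $2$. We may thus assume that any two distinct large primes have unlinked colours.

By Rankin's trick, the terms in which some $\x_\alpha$ has no large prime contribute $\ll e^{|y|}Y^{O(1)}\exp(-Y^{\eps-\eta})$. In the other terms, select one large prime from each $\x_\alpha$. For each $j\in\Theta$, some $(j,\chi^{(j)})$ is conjugate to the colour of a selected prime. If $(i,\chi)$ is conjugate to the colour of any unselected large prime, then
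\begin{equation}\label{eq:rigid}
\chi_j=(\chi_i^{(j)})^{-1}\quad\text{for all }j\in\Theta.
\end{equation}
So the unselected large primes of $\x_\alpha$ all have the same colour. This colour is determined by the selected colours, and it is defined over $F_\alpha$.

We may now take absolute values. After fixing the selected colours, each unselected large prime $w$ has weight at most $g_1(w)$, and every other prime has weight $O(1)$. For a non-negative multiplicative function $h$ on squarefree ideals which is bounded on primes, we have the standard bound
$$\sum_{\N\dd\le R}h(\dd)\ll\frac{R}{\log 2R}\exp\Big(\sum_{\N w\le R}\frac{h(w)}{\N w}\Big).$$
Convolving this with the selected prime, we find that the sum over $\x_\alpha$ is $\ll e^{y_\alpha}y_\alpha^{\delta_\alpha-1}Y^{O(\eta)}$. If $\x_\alpha$ has at most two large primes, then the same bound holds with $\delta_\alpha$ replaced by $0$. As $y_\alpha^{\delta_\alpha}\geq Y^{\eps\delta_\alpha}$, such terms are negligible for small $\eta$.

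We may therefore assume that each $\x_\alpha$ has at least three large primes. Any two of them have the same colour, as we see from \eqref{eq:rigid} on selecting a third. These colours are unlinked to each other and to themselves, so they are the rows of some $\chi\in\mathfrak X$. Conversely, the rows of any $\chi\in\mathfrak X$ are unlinked. By Lemma \ref{lem:reciprocity}, our sum has become
\begin{equation}\label{eq:step1}
\sum_{\chi\in\mathfrak X}\sum_x\Phi(y(x)-y,x^1)\epsilon_\chi(x)\prod_{\substack{w\mid x\\ w\text{ large}}}g_\chi(w)\prod_{\substack{w\mid x\\ w\text{ small}}}f_{t,w}(x)\overline{\theta_\chi(x,w)},
\end{equation}
where $x$ is simple with at least three large primes in each $\x_\alpha$. Note that $\psi_0\epsilon_\chi$ is a finite linear combination of characters $\psi$ of $\G^1$.

\subsubsection{The small primes}
Fix $\chi$ and $\psi$, and expand each factor of the last product in \eqref{eq:step1} into coloured primes. The coefficients are bounded by $1$, and that of the trivial colour is $g_\chi(w)$. The large primes now have trivial colour. For each non-trivial colour $\cc$, let $\dd_\cc$ be the product of the primes of that colour. Such a $\cc$ is linked to the trivial colour of some $\alpha\in J$. If $\N\dd_\cc>Y^A$ for some $\cc$, take the first such $\cc$ and apply \eqref{eq:typeII} to $\dd_\cc$ and the last prime of $\x_\alpha$.

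Suppose instead that all $\N\dd_\cc\le Y^A$ but that some $\dd_\cc\neq(1)$, and choose $\alpha$ accordingly. Sum over the last prime $w$ of $\x_\alpha$, and over its generators $d$ modulo $\U$, with everything else fixed. Apart from a constant and a smooth weight, the summand is
$$g_\chi(w)\psi(d)\prod_\cc\theta_\cc(d,\dd_\cc).$$
The product is a non-trivial character of $d$, whose modulus is prime to $S$ and has norm $Y^{O(A)}$. The sum over generators either vanishes, or leaves $g_\chi$ times a Hecke character which is ramified outside $S$. Such a character does not factor through $\Gal(K'/F_\alpha)$. The prime $w$ runs over an interval of norms exceeding $z$, with $O(Y)$ exceptions. Lemma \ref{lem:SW} and partial summation therefore save an arbitrary power of $Y$.

Only the trivial colours remain. The estimates of the previous step allow us to drop the condition on the number of large primes, so we are left with
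\begin{equation}\label{eq:step2}
\sum_{\chi\in\mathfrak X}\ \sum_{x\text{ simple}}\Phi(y(x)-y,x^1)\epsilon_\chi(x)\prod_{w\mid x}g_\chi(w).
\end{equation}

\subsubsection{The main term}
A character $\psi$ of $\G^1$ contributes to \eqref{eq:step2} only if it is trivial on $\OO_{E,S}^*$, in which case it defines a Hecke character of each $F_\alpha$. Put $h=g_\chi\psi$ on degree one primes. The generating series of $h$ over simple ideals is $\prod_v(1+\sum_{w\mid v}h(w)q_v^{-s_w})$, where $s_w=s_\alpha$ for primes of $F_\alpha$. It is the product of the series $\prod_w(1+h(w)\N w^{-s_\alpha})$ for $\alpha\in J$, and a Dirichlet series which converges absolutely when all $\operatorname{Re}s_\alpha>1/2$.

By Lemma \ref{lem:SW}, $h$ has a mean value $\mu_\alpha$ on the primes of $F_\alpha$, with an error which saves any power of the logarithm. We have $|\mu_\alpha|\le\delta_\alpha$. The Landau--Selberg--Delange theorem \cite[Thm.~1]{GK} shows that the partial sums up to $R$ of the $\alpha$-th series are $(c_\alpha/\Gamma(\mu_\alpha)+o(1))R(\log R)^{\mu_\alpha-1}$, where $c_\alpha$ is its leading coefficient at $s_\alpha=1$. Dominated convergence takes care of the remaining factor.

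Thus $(\chi,\psi)$ is negligible unless $\mu_\alpha=\delta_\alpha$ for all $\alpha$. Let $\mathcal S_t$ be the set of such pairs. It contains $(1,1)$, and it is finite since the components of $\psi$ must be characters of the groups $\Gal(K'/F_\alpha)$. As $|h|\le g_1$, equality of the means on these finite groups forces $h=g_1$. So all pairs in $\mathcal S_t$ give the same sum over ideals. We obtain the theorem with
\begin{equation}\label{eq:Psi}
\begin{split}
\Psi_t&=\frac{[\OO_{E,S}^*:\U]\,\mathfrak S_S}{\prod_\alpha\Gamma(\delta_\alpha)}\sum_{(\chi,\psi)\in\mathcal S_t}\epsilon_\chi\overline\psi,\\
\mathfrak S_S&=\lim_{s\to1^+}(s-1)^{\sum\delta_\alpha}\prod_{v\notin S}\Big(1+\sum_{w\mid v}\frac{g_1(w)}{q_v^s}\Big)>0.
\end{split}
\end{equation}
The function $\Psi_t$ is non-negative because $f$ is. Every term of the sum equals $1$ at the identity, so $\Psi_t(1)>0$. \qed

\section{Counting functions associated to Kummer systems}\label{sec:counting}
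\subsection{The set-up}\label{sec:setup}
Fix a Kummer system $\Omega$ and a group $P$ for which $\mathcal T=\{t\in T(F)_\Omega:P_t=P\}$ is non-empty. The bundle $L$ is $\QQ$-linearly equivalent to a boundary divisor $\sum\lambda_DD$. Let $\varphi_L$ be the $\g$-invariant function on $X_*\otimes\RR$ which is linear on the cones of the fan and has $\varphi_L(e_D)=\lambda_D$. Define
$$a=a(P)=\min\{s\in\RR: s\varphi_L+\xi\geq1\text{ on }\E(P)\text{ for some }\xi\in X^*(T)_\RR\}.$$
By Lemma \ref{lem:monodromy} the constraints include those at the $ne_D$, and these imply all but finitely many of the others. So this is a rational linear programme. It is feasible because $L$ is big, and $a>0$ because the constraints make $sL$ big. Fix an optimal $\varphi=a\varphi_L+\xi$, and note that $\varphi(e)\gg\|e\|$.

Let $\A$ be the finite set of orbits in $\E(P)$ on which $\varphi=1$. Put $\delta_\alpha=\delta_\alpha(P)$ and
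$$\Lambda:\RR^\A\to\Hom(X^*(T),\RR),\qquad y\mapsto\sum_\alpha y_\alpha\langle\cdot,e_\alpha\rangle.$$
The cone $C$ of \S\ref{sec:cones} is non-zero. Otherwise, by Gordan's alternative, some $\xi$ would be positive on all the $e_\alpha$, and adding a small multiple of it to $\varphi$ would allow us to decrease $a$. Let $b=b(P)$, $m=m(P)$ and $\M$ be as in \S\ref{sec:cones}.

\begin{theorem}\label{thm:general}
There exists $c>0$ such that
$$\#\{t\in\mathcal T:H(t)\le B\}\sim cB^a(\log B)^{b-1}(\log\log B)^{m-1},\quad\text{as }B\to\infty.$$
\end{theorem}

Enlarge $S$ so that \S\ref{sec:quasi} applies to every $J\subset\A$, and so that the metric on $L$ is the standard toric one outside $S$. For $t\in\mathcal T$ and $\alpha\in\A$, let $\x_\alpha$ be the product of the primes at which $t$ has type $e_\alpha$, and let $y_\alpha=\log\N\x_\alpha$. Let $\n$ record all other non-zero types $e_v$ of $t$, together with their primes, and put $h(\n)=\sum\varphi(e_v)\log q_v$. The description of toric heights in \cite{BT} and the product formula give
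\begin{equation}\label{eq:height}
a\log H(t)=h_S(t)+h(\n)+|y|,\qquad\|\Lambda y\|\ll r(t):=1+h(\n)+\|\log_St\|.
\end{equation}
Here $\log_S$ is the usual proper homomorphism from $T(F_S)=\prod_{v\in S}T(F_v)$ to a real vector space, and $h_S$ is continuous with $\kappa\|\log_St\|-O(1)\le h_S(t)\ll1+\|\log_St\|$. Put $\ell=a\log B$ and write $\mathcal N(\ell)$ for the counting function in the theorem.

\subsection{Negligible points}
Fix $\n$, a unit cube containing $\log_St$, and the vector $\lceil y\rceil$, whose support we call $J$. Then $t=t_0\iota(x)$ with $x$ simple, where $t_0$ has $O(1)$ possible values modulo $n$-th powers and $A_JP_{t_0}=P$. Each ideal $\x$ arises from $O(1)$ points $t$. By Theorem \ref{thm:upper}, the number of such $t$ is
\begin{equation}\label{eq:boxes}
\ll_\eps e^{\eps h(\n)}e^{|y|}\prod_{\alpha\in\A}(1+y_\alpha)^{\delta_\alpha-1}.
\end{equation}
By \eqref{eq:height} and Lemma \ref{lem:cone}(1), the given $\n$ and cube therefore contribute
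$$\ll_\eps r(t)^{O(1)}\exp\big(-(1-\eps)h(\n)-\kappa\|\log_St\|\big)\M(\ell)$$
to $\mathcal N(\ell)$. The types in $\n$ satisfy $\varphi\geq1+\kappa$, by Lemma \ref{lem:monodromy}(1). Hence the Euler product $\sum_\n e^{-(1-3\eps)h(\n)}$ converges for small $\eps$, and we deduce that
\begin{equation}\label{eq:tail}
\#\{t\in\mathcal T:H(t)\le B,\ r(t)>r\}\ll e^{-\kappa r}\M(\ell).
\end{equation}

Now fix $r,A\geq1$ and a rational $0<\eps<1/4$. Call $t$ \emph{exceptional} if $|y|\le\ell/2$ or some $y_\alpha$ lies in $[A,\ell^{2\eps}]$. By \eqref{eq:boxes} and Lemma \ref{lem:cone}, the exceptional points with $r(t)\ll r$ contribute
\begin{equation}\label{eq:exceptional}
\ll_r(A^{-\kappa}+\eps+o(1))\M(\ell).
\end{equation}

\subsection{The asymptotic formula}\label{sec:asymptotic}
At the cost of \eqref{eq:tail}, we impose $h(\n)\le r$ and insert a continuous weight on $T(F_S)$ which decreases from $1$ to $0$ as $\|\log_St\|$ goes from $r$ to $r+1$. Partition the points according to $\n$, the set $J=\{\alpha:y_\alpha>A\}$, and the ideals $\x_\alpha$ for $\alpha\notin J$. There are finitely many parts. In a given part, let $S'$ be the union of $S$ and the primes below $\n$ and these ideals. The conditions at $S'$ are expressed by a weight $W\in C_c(T(F_{S'}))$ with $W\geq0$. From now on $y$ denotes $(y_\alpha)_{\alpha\in J}$, so that $\Lambda y$ is bounded and $a\log H(t)=h_{S'}(t)+|y|$.

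If $J$ is not the support of a non-zero face of $C$, then either $J$ is empty or some coordinate of $y$ is bounded, by Hoffman's bound. The whole part is then exceptional for large $\ell$. So let $J=\supp C'$. Choose a linear projection $y\mapsto y'$ of $\RR^J$ onto the span $\RR C'=\RR^J\cap\ker\Lambda$ with $|y'|=|y|$. Then $y-y'$ is bounded. Up to exceptional points and an error $o(\M(\ell))$, we may replace the conditions $y_\alpha>A$ by the weight $\varpi(y)=\prod_{\alpha\in J}\omega(y'_\alpha-|y|^\eps)$. We arrive at the sum
$$\Sigma(\ell)=\sum_tW(t)\varpi(y)\mathbf 1_{h_{S'}(t)+|y|\le\ell},$$
taken over the $t\in\mathcal T$ whose non-zero types outside $S'$ lie in $J$.

\begin{lemma}\label{lem:limit}
The ratio $\Sigma(\ell)/\M(\ell)$ converges as $\ell\to\infty$.
\end{lemma}
\begin{proof}
Replacing the indicator function by $\omega((\ell-|y|-h_{S'}(t))/\eta)$ gives a sum $\Sigma_\eta(\ell)$ between $\Sigma(\ell-\eta)$ and $\Sigma(\ell)$. As $\M(\ell-\eta)/\M(\ell)\to e^{-\eta}$, it suffices to treat $\Sigma_\eta$ for each $\eta>0$.

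We use \S\ref{sec:quasi} with $S'$ in place of $S$. Write $t=ut_0\iota(x)$, where $x$ is simple, $u$ lies in the group of $n$-th powers in $T(\OO_{F,S'})$, and $t_0$ lies in a finite set of coset representatives. When $|y|$ is large and $\varpi(y)\neq0$, Lemma \ref{lem:monodromy}(3) turns the condition $P_t=P$ into $A_JP_{t_0}=P$. Summing over these $t_0$, we obtain
\begin{gather*}
\Sigma_\eta(\ell)=\frac1{[\OO_{E,S'}^*:\U]}\sum_{t_0}\sum_{x\in E^*/\U}f_{t_0}(x)\varpi(y(x))W_{t_0}(x,\ell-|y(x)|)+O(1),\\
W_{t_0}(x,\lambda)=\sum_uW(ut_0\iota(x))\,\omega\big((\lambda-h_{S'}(ut_0\iota(x)))/\eta\big),
\end{gather*}
where $f_{t_0}$ is the function $f$ attached to $t_0$. The sum over $u$ is locally finite. The map $\iota$ sends $y\in\RR^J\subset E_{S'}^*$ to the exponential of $[F:\QQ]^{-1}\sum y_\alpha\bar e_\alpha$, where $\bar e_\alpha$ is the average of the orbit $\alpha$, and so it kills $\RR C'$. Thus $W_{t_0}$ is a continuous function on $(\G/\RR C')\times\RR$. It has compact support in the first variable, by the product formula. It vanishes for large negative $\lambda$ and is independent of $\lambda$ for large positive $\lambda$.

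In particular our weights are bounded and equicontinuous as $\ell$ varies. Take a partition of unity on $\RR^J$ by lattice translates of a fixed function, and apply Theorem \ref{thm:box} to each term. By Lemma \ref{lem:cone}(1), the errors add up to $o(\M(\ell))$. In the main term we may replace $y_\alpha^{\delta_\alpha-1}$ by $(y'_\alpha)^{\delta_\alpha-1}$. This gives
\begin{gather*}
\Sigma_\eta(\ell)=\int_1^\infty I(\ell-s)e^sv_\eps(s)\,\mathrm ds+o(\M(\ell)),\\
I(\lambda)=\frac1{[\OO_{E,S'}^*:\U]}\sum_{t_0}\int_{\G/\RR C'}W_{t_0}(x,\lambda)\Psi_{t_0}(x^1)\,\mathrm dx.
\end{gather*}
Lemma \ref{lem:cone}(3) and dominated convergence now yield
\begin{equation}\label{eq:limit}
\lim_{\ell\to\infty}\frac{\Sigma_\eta(\ell)}{\M(\ell)}=c_\eps(C')\int_\RR I(\lambda)e^{-\lambda}\,\mathrm d\lambda.\qedhere
\end{equation}
\end{proof}

By \eqref{eq:tail}, \eqref{eq:exceptional} and Lemma \ref{lem:limit}, the upper and lower limits of $\mathcal N(\ell)/\M(\ell)$ are finite and differ by $O(e^{-\kappa r})+O_r(A^{-\kappa}+\eps)$. Letting $\eps\to0$ and $A\to\infty$, and then $r\to\infty$, we see that the limit exists.

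\subsection{Non-vanishing of the leading constant}
Let $C'$ be the largest member of a chain of $m$ critical faces, so that $c_\eps(C')>0$. Choose $t_0\in\mathcal T$ and $S'\supset S$ with $t_0\in T(\OO_{F,S'})$. Since $J\subset\A$, we have $A_JP_{t_0}=P$. Choose $0\le W\le1$ supported in $\prod_{v\in S'}\Omega_v$ with $W(t_0)=1$, so that $\Sigma_\eta\le\mathcal N$. As $\Psi_{t_0}(1)>0$, we have $I(\lambda)>0$ for large $\lambda$. Hence \eqref{eq:limit} is positive, which completes the proof of Theorem \ref{thm:general}. \qed

\subsection{Proof of the main results}
Theorem \ref{thm:twists} follows from Lemmas \ref{lem:Brauer} and \ref{lem:twists}, on summing Theorem \ref{thm:general} over the finitely many $P$ which occur. The exponents are the lexicographic maximum of the triples $(a(P),b(P),m(P))$.

\begin{proof}[Proof of Theorem \ref{thm:Brauer}]
Let $\Omega$ be as in Lemma \ref{lem:Brauer}. As $Z_e$ is a subgroup, $\E(P)$ is the set of all $e\neq0$ with $e(\mu_n)\subset P$. Let $U'$ be a cover and let $P$ be the image of $\pi_1(U')$ in $G$. If $D'/D$ is unramified, then $e_D$ lifts to $U'$, and $(t,s)\mapsto te_D(s)$ extends to a smooth map taking $s=0$ to $D'$ with geometrically connected fibres. Lemma \ref{lem:Brauer} then gives $1/|\partial_{D'}(\br)|=\delta_{e_D}(P)$. So we can only increase $(b(U'),m(U'))$ by replacing $U'$ with the intermediate cover $U_P=T_K/P$, which is unramified over $D$ exactly when $e_D\in\E(P)$.

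Every $t\in U(F)_\br$ lifts to $U_{P_t}$. Conversely, suppose that $t_0\in U(F)_\br$ lifts to $U_P$, so that $P_{t_0}\subset P$. Choose $J$ with $A_J=P\cap T[n]$, and enlarge $S$ so that $t_0$ is $S$-integral. Since $\Psi_{t_0}(1)>0$, Theorem \ref{thm:box} provides $x$ with $f(x)=1$ and all $\x_\alpha\neq(1)$, which is an $n$-th power in $E_S^*$. Then $t=t_0\iota(x)$ lies in $U(F)_\br$ and has $P_t=P$. So the groups which occur are exactly those for which $U_P$ is a cover. In particular $G$ occurs.

The effective cone is generated by the boundary components, so we may write $a(L)L$ as $\sum\lambda_DD$ with all $\lambda_D\geq1$. The associated piecewise linear function $\varphi$ is at least $1$ on $X_*\setminus0$, with equality only at the conjugates of the $e_D$ with $\lambda_D=1$. As $\Pic(X)_\RR$ is the space of boundary divisors modulo $X^*(T)_\RR$, the coordinates $y_D=\langle y,D\rangle$ identify $C_L$ with the cone of $y\geq0$ which are supported on these $D$ and satisfy $\Lambda y=0$. If $U_P$ has no unramified face, then Gordan's alternative gives $a(P)<a(L)$. Otherwise, pairing the constraints with a non-zero point of such a face shows that $a(P)=a(L)$ and that $\varphi$ is optimal. The cone $C$ is then the largest unramified face, so $(b(P),m(P))=(b(U_P),m(U_P))$.

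The first assertion follows by summing over $P$. The second is the case $P=G$, where $Z$ is the union of the images of the $U_P(F)$ with $P\neq G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
We always have $b\geq\rho(X)-\Delta_X(\br)$. The $n$-th powers in $T(F)$ are Zariski dense, so finitely many translates by them of a given dense open subset cover $T$. These translations preserve $T(F)_\br$ and change $H$ by bounded factors. Shrinking $U$ therefore does not change the order of magnitude, and the criterion follows. If $\rho(X)=1$, then $C_L$ is a ray whose support is the whole boundary. As $\overline X$ is simply connected, it is unramified only for the trivial cover.
\end{proof}

\subsection{Calculation of the leading constant}
Let $L=-K_X$ and $P=G$, so that $\A$ is the set of boundary components $D_\alpha$ and $\delta_\alpha=1/|\partial_{D_\alpha}(\br)|$. Following \cite{Lou}, let $\Sub(X,\br)$ be the group of $\beta\in\Br U$ with $\partial_{D_\alpha}\beta\in\partial_{D_\alpha}(\br)$ for all $\alpha$. It is finite modulo $\Br F$. Let $\tau_v$ be the local Tamagawa measures, and consider the virtual Artin $L$-function
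\begin{equation}\label{eq:L}
L_\br(s)=L(X^*(\overline T),s)^{-1}\prod_{\alpha\in\A}\zeta_{F_\alpha}(s)^{\delta_\alpha}.
\end{equation}
Let $L_\br^*$ be its leading coefficient at $s=1$ and let $\lambda_v$ be its local factors there, with $\lambda_v=1$ for archimedean $v$. For $\beta\in\Sub(X,\br)$ put
$$\tau_\br(\beta)=L_\br^*\prod_v\lambda_v^{-1}\int_{T(F_v)_\br}e^{2\pi\mathrm i\inv_v\beta}\,\mathrm d\tau_v.$$
For almost all $v$ the integral is $\tau_v(T(\OO_v))(1+\sum_{w\mid v}g_1(w)/q_v+O(q_v^{-2}))$, so the product converges when ordered by $q_v$.

\begin{theorem}\label{thm:constant}
Suppose that $b(U,C')<\rho(X)-\Delta_X(\br)$ for every proper non-zero face $C'$ of $C_L$. Then the leading constant for $U(F)_\br\setminus Z$ is
$$c=\alpha(X,\br)\sum_{\beta\in\Sub(X,\br)/\Br F}\tau_\br(\beta),\quad
\alpha(X,\br)=\int_{\substack{y\in C_L\\ \langle y,-K_X\rangle=1}}\prod_{\alpha\in\A}\frac{\langle y,D_\alpha\rangle^{\delta_\alpha-1}}{\Gamma(\delta_\alpha)}\,\mathrm dy,$$
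where $\mathrm dy$ is normalised so that $\alpha(X,0)$ is Peyre's effective cone constant.
\end{theorem}

The same integral appears in the convergence hypothesis of \cite{MSSW}.

\begin{proof}
Let $S$ grow through initial segments of places. Let $c_S$ be the leading constant for the points whose non-zero types outside $S$ lie in $\A$. By \eqref{eq:tail} we have $c_S\to c$. We compute $c_S$ as in \S\ref{sec:asymptotic}. Only $J=\A$ contributes, and by homogeneity $c_\eps(C)=\alpha(X,\br)\prod\Gamma(\delta_\alpha)$. Let $\eta\to0$ in \eqref{eq:limit}, and let $W$ increase to the indicator function $\mathbf 1_\Omega$ of $\prod_{v\in S}\Omega_v$. Using \eqref{eq:Psi}, we find that
\begin{equation}\label{eq:cS}
c_S=\alpha(X,\br)\mathfrak S_S\sum_{t_0,u}\int_{\G/\RR C}(\mathbf 1_\Omega e^{-h_S})(ut_0\iota(x))\sum_{(\chi,\psi)\in\mathcal S_{t_0}}(\epsilon_\chi\overline\psi)(x^1)\,\mathrm dx.
\end{equation}
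Here $\mathfrak S_S$ does not depend on $t_0$, because the rays generate $X_*$ and so $A_\A=T[n]$.

By \eqref{eq:Fourier}, the condition $g_\chi\psi=g_1$ says that, for each $\alpha$, the row of $\chi$ and $\overline\psi$ together define a character of $Q[n]\rtimes\Gal_{F_\alpha}$ which is trivial on the preimage of $Z_\alpha$. Thus $\mathcal S_{t_0}$ is in bijection with the set of tuples $\gamma\in\prod_\alpha\partial_{D_\alpha}(\br)$ whose geometric parts pull back to the rows of a matrix in $\mathfrak X$. Such a matrix descends to an invariant alternating form on $X_*$, that is, to a Galois invariant element of $\Br\overline T=\Hom(\bigwedge^2X_*,\QQ/\ZZ(-1))$. Conversely the residues of any element of $\Sub(X,\br)$ form such a tuple.

Demeio \cite[Thm.~1.1]{Dem} has shown that, over a number field, every Galois invariant element of $\Br\overline T$ comes from $\Br T$. Choose such a lift $\beta_\gamma$ with $\beta_\gamma(1)=0$. Its residues differ from $\gamma$ by a tuple $\psi_\gamma$ of finite order Hecke characters of the $F_\alpha$. For large $S$, global reciprocity gives
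$$(\epsilon_\chi\overline\psi)(x)=\exp\Big(-2\pi\mathrm i\sum_{v\in S}\inv_v\beta_\gamma(ut_0\iota(x))\Big)\psi_\gamma(x)$$
for all simple $x$. It then holds for all $x\in E_S^*$, since both sides factor through a finite quotient, in which every class contains a simple element by Chebotarev's theorem.

In what follows $\kappa_S$ denotes a positive number, not always the same, which is independent of $\br$ and the metric. The homomorphism $\iota:\G/\RR C\to T(F_S)/T(\OO_{F,S})$ is proper, with open image of finite index. It therefore pushes $\psi_\gamma\,\mathrm dx$ forward to $\kappa_S\sum\psi'\,\mathrm dt$, where $\psi'$ runs over the characters with $\psi'\circ\iota=\psi_\gamma$. For large $S$, these are all the automorphic characters of $T$ with this property. By \cite[Thm.~4.5, Lem.~4.7]{Lou}, they correspond to the algebraic Brauer classes vanishing at $1$ which correct the residues of $\beta_\gamma$ to $\gamma$, taken modulo the finite group of everywhere locally trivial classes. Summing over $\gamma$ thus produces all of $\Sub(X,\br)/\Br F$, modulo this finite group. As $e^{-h_S}\mathrm dt$ is proportional to $\prod_{v\in S}\tau_v$, the formula \eqref{eq:cS} becomes
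$$c_S=\kappa_S\,\alpha(X,\br)\mathfrak S_S\sum_\beta\prod_{v\in S}\int_{T(F_v)_\br}e^{2\pi\mathrm i\inv_v\beta}\,\mathrm d\tau_v.$$
Comparing \eqref{eq:Psi} with \eqref{eq:L} gives $\mathfrak S_S=\kappa_S(1+o(1))L_\br^*\prod_{v\in S}\lambda_v^{-1}$. Hence $c_S=\kappa_S\,\alpha(X,\br)(\sum_\beta\tau_\br(\beta)+o(1))$.

Finally take $\br=0$ and the Batyrev--Tschinkel metric. Then $Z$ is negligible, since only proper faces can be unramified for a non-trivial cover. The formula of the theorem is then Peyre's constant, which is correct by \cite{BT}. Thus $\kappa_S\to1$, and the result follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} V. Batyrev and Y. Tschinkel, Manin's conjecture for toric varieties. \emph{J. Algebraic Geom.} 7 (1998), 15--53.
\bibitem{BLS} T. Browning, J. Lyczak and R. Sarapin, Local solubility for a family of quadrics over a split quadric surface. arXiv:2203.06881.
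\bibitem{CKR} S. Chan, P. Koymans and N. Rome, Serre's problem for multiple conics. arXiv:2504.21792.
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques. \emph{Illinois J. Math.} 44 (2000), 884--888.
\bibitem{Dem} J. Demeio, The Brauer group of tori. arXiv:2410.20616.
\bibitem{Fog} E. Fogels, On the zeros of Hecke's $L$-functions I. \emph{Acta Arith.} 7 (1962), 87--106; \"Uber die Ausnahmenullstelle der Heckeschen $L$-Funktionen. \emph{Acta Arith.} 8 (1963), 307--309.
\bibitem{FK} \'E. Fouvry and J. Kl\"uners, On the 4-rank of class groups of quadratic number fields. \emph{Invent. Math.} 167 (2007), 455--513.
\bibitem{FI} J. Friedlander and H. Iwaniec, Ternary quadratic forms with rational zeros. \emph{J. Th\'eor. Nombres Bordeaux} 22 (2010), 97--113.
\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, The spin of prime ideals. \emph{Invent. Math.} 193 (2013), 697--749.
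\bibitem{Gol} L. J. Goldstein, A generalization of the Siegel--Walfisz theorem. \emph{Trans. Amer. Math. Soc.} 149 (1970), 417--429.
\bibitem{GK} A. Granville and D. Koukoulopoulos, Beyond the LSD method for the partial sums of multiplicative functions. \emph{Ramanujan J.} 49 (2019), 287--319.
\bibitem{HB} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem. \emph{Invent. Math.} 111 (1993), 171--195.
\bibitem{Hof} A. J. Hoffman, On approximate solutions of systems of linear inequalities. \emph{J. Res. Nat. Bur. Standards} 49 (1952), 263--265.
\bibitem{KPSS} P. Koymans, R. Paterson, T. Santens and A. Shute, Local solubility of generalised Fermat equations. arXiv:2501.17619.
\bibitem{KR} P. Koymans and N. Rome, Weak approximation on the norm one torus. arXiv:2211.05911.
\bibitem{Lou} D. Loughran, The number of varieties in a family which contain a rational point. \emph{J. Eur. Math. Soc.} 20 (2018), 2539--2588. arXiv:1310.6219.
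\bibitem{LRS} D. Loughran, N. Rome and E. Sofos, The leading constant for rational points in families. arXiv:2210.13559.
\bibitem{LS} D. Loughran and A. Smeets, Fibrations with few rational points. \emph{Geom. Funct. Anal.} 26 (2016), 1449--1482.
\bibitem{LTT} D. Loughran, R. Takloo-Bighash and S. Tanimoto, Zero-loci of Brauer group elements on semi-simple algebraic groups. \emph{J. Inst. Math. Jussieu} 19 (2020), 1467--1507.
\bibitem{MSSW} V. Mitankin, L. Sch\"afer, D. Schindler and F. Wilsch, On everywhere locally soluble varieties in families over toric bases. arXiv:2609.01825.
\bibitem{Mit} T. Mitsui, Generalized prime number theorem. \emph{Jap. J. Math.} 26 (1956), 1--42.
\bibitem{Ros} M. Rost, Chow groups with coefficients. \emph{Doc. Math.} 1 (1996), 319--393.
\bibitem{Ser} J.-P. Serre, Sp\'ecialisation des \'el\'ements de $\Br_2(\QQ(T_1,\dots,T_n))$. \emph{C. R. Acad. Sci. Paris} 311 (1990), 397--402.
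\bibitem{Sof} E. Sofos, Serre's problem on statistics of Brauer symbols. arXiv:2609.13142.
\bibitem{TZ} J. Thorner and A. Zaman, A unified and improved Chebotarev density theorem. \emph{Algebra Number Theory} 13 (2019), 1039--1068.
\bibitem{Wil} C. Wilson, Asymptotics for local solubility of diagonal quadrics over a split quadric surface. arXiv:2404.11489.
\end{thebibliography}

\end{document}
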